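# Liouville CFT on the pseudosphere: the ZZ formula, the conformal bootstrap and the large genus limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Physics predicts two kinds of conformal boundary conditions for Liouville conformal field theory. The probabilistic theory has been developed for the first, which is of Neumann type. We construct the second, the Zamolodchikov–Zamolodchikov (ZZ) condition, where the field equals $+\infty$ on the boundary. The construction covers all $\gamma\in(0,2)$ and all compact Riemann surfaces with boundary. We then obtain the following results.

1. On the disc, the ZZ measure is the largest Liouville Gibbs state, and the only Möbius invariant one with integrable field.
2. Its one-point function is given by the formula conjectured by Zamolodchikov and Zamolodchikov in 2001.
3. The conformal bootstrap holds with ZZ boundaries, and the annulus partition function is the character of the vacuum Virasoro module.
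4. The ZZ measure is the local limit of Liouville theory on closed hyperbolic surfaces of large genus. This gives the exact exponential growth rate of the Liouville partition function in the genus.

## 1 Introduction

Liouville conformal field theory (LCFT) on a surface $(\Sigma,g)$ is the path integral with action
$$\frac1{4\pi}\int_\Sigma\big(|d\phi|_g^2+QK_g\phi+4\pi\mu e^{\gamma\phi}\big)\,dv_g .$$
Throughout the paper $\gamma\in(0,2)$, $\mu>0$, and
$$b=\tfrac\gamma2,\qquad Q=b+b^{-1},\qquad c_L=1+6Q^2,\qquad \Delta_\alpha=\tfrac\alpha2(Q-\tfrac\alpha2).$$

On closed surfaces the theory was constructed in [DKRV, GRV]. Its structure constant was computed in [KRV2], and the conformal bootstrap was proved in [GKRV1, GKRV2]. On surfaces with boundary, the same program has been carried out for the Neumann type condition of [FZZ]. The structure constants are in [ARS, ARSZ]. The bootstrap was proved by Wu [Wu] for the annulus and then developed for general surfaces in [GRVW, GRW].

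A. and Al. Zamolodchikov [ZZ] predicted a second boundary condition. It quantizes the complete hyperbolic metric, so that the disc becomes the hyperbolic plane, or *pseudosphere*. In non-critical string theory it describes D-instantons, and it appears next to the Neumann condition in Martinec's annulus amplitudes [Ma]. The difficulty for a rigorous treatment is that the total volume is infinite, and the measure is singular with respect to the Gaussian free field (GFF). To our knowledge it has not been constructed before.

Let $\Sigma$ be a compact connected Riemann surface with nonempty boundary. A *field* on $\Sigma$ is a distribution in each chart, transforming as $\phi\mapsto\phi\circ f+Q\log|f'|$. Let $X$ be the Dirichlet GFF, and let $u$ be a field that is harmonic in each chart and smooth up to the boundary. For $\phi=X+u$, with circle averages $\phi_\varepsilon$, the Gaussian multiplicative chaos (GMC) is $M=\lim\varepsilon^{\gamma^2/2}e^{\gamma\phi_\varepsilon}d^2z$. Set
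$$Z_\Sigma(u)=\mathbb E\big[e^{-\mu M(\Sigma)}\big],\qquad \mathbb E_{\Sigma,u}[O]=Z_\Sigma(u)^{-1}\,\mathbb E\big[O(\phi)e^{-\mu M(\Sigma)}\big].$$
We write $\mathbb P_{\Sigma,u}$ for this probability measure. For distinct interior points and weights $\alpha_i<Q$, its correlation functions are
$$\Big\langle\prod_iV_{\alpha_i}(z_i)\Big\rangle_{\Sigma,u}=\lim_{\varepsilon\to0}\mathbb E_{\Sigma,u}\Big[\prod_i\varepsilon^{\alpha_i^2/2}e^{\alpha_i\phi_\varepsilon(z_i)}\Big].$$
We say that measures *converge locally* if the expectation converges for every bounded measurable function of the field in a compact subset of the interior. Gibbs states for the Liouville interaction are called *Liouville states* and are defined in Section 2.

**Theorem 1.1.**

1. *As $\lambda\to+\infty$, the measures $\mathbb P_{\Sigma,u+\lambda}$ converge locally, together with all their correlation functions. The limit $\mathbb P^{ZZ}_\Sigma$ does not depend on $u$. In particular it is conformally invariant.*
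2. *On the unit disc $\mathbb D$, the measure $\mathbb P^{ZZ}=\mathbb P^{ZZ}_{\mathbb D}$ is a Liouville state and stochastically dominates every Liouville state. It is the only Möbius invariant Liouville state under which the field is integrable.*

With $l(x)=\Gamma(x)/\Gamma(1-x)$, define
$$\mathcal N=\big(\pi\mu\, l(b^2)\big)^{-Q/\gamma}\,\frac{\Gamma(1+bQ)\Gamma(1+Q/b)}{Q},$$
$$U_{ZZ}(\alpha)=\mathcal N\,\frac{\big(\pi\mu\, l(b^2)\big)^{(Q-\alpha)/\gamma}\,(Q-\alpha)}{\Gamma\big(1+b(Q-\alpha)\big)\,\Gamma\big(1+(Q-\alpha)/b\big)} .\tag{1.1}$$

**Theorem 1.2 (ZZ formula).** *For all $\alpha<Q$ and $z\in\mathbb D$,*
$$\langle V_\alpha(z)\rangle^{ZZ}=U_{ZZ}(\alpha)\,(1-|z|^2)^{-2\Delta_\alpha}.$$

The bootstrap formula for a general surface is (7.6). Here are its two simplest cases. Let $\mathbb A_t=[0,t]\times\mathbb T$ be the flat annulus of circumference $2\pi$.

**Theorem 1.3 (Conformal bootstrap).**

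1. *With $\tilde q=e^{-2\pi^2/t}$,*
$$\lim_{\lambda\to\infty}\frac{e^{2Q\lambda}Z_{\mathbb A_t}(\lambda)}{Z_{\mathbb D}(\lambda)^2}=\sqrt{\frac t{2\pi}}\int_0^\infty|U_{ZZ}(Q+iP)|^2e^{-tP^2/2}dP=\frac{\mathcal N^2}{4\pi^2}\,\tilde q^{-Q^2/4}(1-\tilde q).$$
2. *For $\alpha_1,\alpha_2<Q$ with $\alpha_1+\alpha_2>Q$, and $0<|z|<1$,*
$$\langle V_{\alpha_1}(0)V_{\alpha_2}(z)\rangle^{ZZ}=\frac1{4\pi}\int_0^\infty C^{\rm DOZZ}_{\gamma,\mu}(\alpha_1,\alpha_2,Q-iP)\,U_{ZZ}(Q+iP)\,|z|^{2(\Delta_{Q+iP}-\Delta_{\alpha_1}-\Delta_{\alpha_2})}\mathcal F_P(|z|^2)\,dP.$$
*Here $\mathcal F_P(x)=1+O(x)$ is the spherical four-point block with external weights $(\Delta_{\alpha_1},\Delta_{\alpha_2},\Delta_{\alpha_2},\Delta_{\alpha_1})$.*

The partition function of the Dirichlet GFF on $\mathbb A_t$ is a constant times $1/\eta(\tilde q)$. After multiplication by it, the limit in part 1 is a constant times $\tilde q^{-c_L/24}\prod_{n\ge2}(1-\tilde q^n)^{-1}$. This is the vacuum character predicted in [ZZ], and it verifies Cardy's condition [Ca].

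Our last result concerns closed surfaces. Let $\Sigma$ be a closed hyperbolic surface of genus $\mathbf g$ and area $A=2\pi(2\mathbf g-2)$. Let $X$ be the GFF with mean zero, put $\phi=c+X$, and define $M$ using geodesic circles. The partition function of [GRV] is
$$Z(\Sigma)=\Big(\frac{\det'\Delta}{A}\Big)^{-1/2}\int_{\mathbb R}\mathbb E\Big[e^{\frac Q{2\pi}\int\phi\,dv-\mu M(\Sigma)}\Big]dc .\tag{1.2}$$
Normalizing the integrand gives a probability measure $\mathbb P_\Sigma$. For $x\in\Sigma$, choose a covering map $\pi:\mathbb D\to\Sigma$ with $\pi(0)=x$. The *field seen from $x$* is $\phi\circ\pi+Q\log\frac2{1-|z|^2}$.

**Theorem 1.4 (Large genus).** *Let $\Sigma_n$ be closed hyperbolic surfaces with systole bounded below. Suppose that the injectivity radius at a uniform point $x_n\in\Sigma_n$ tends to infinity in probability.*

1. *In probability with respect to $x_n$, the law of the field seen from $x_n$ converges locally to $\mathbb P^{ZZ}$, together with the correlation functions with weights in $[0,Q)$.*
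2. *If the spectral gap of $\Sigma_n$ is also bounded below, then*
$$\lim_{n\to\infty}Z(\Sigma_n)^{\frac1{2\mathbf g_n-2}}=(2\pi)^{-5/4}\,e^{\frac18-\zeta'(-1)}\,(e/4)^{Q^2/2}\,\mathcal N .$$

By Mirzakhani's estimates [Mi], both conclusions hold in probability for Weil–Petersson random surfaces.

**Remark 1.5.** We treat the basic ZZ condition, labelled $(1,1)$ in [ZZ]. That paper also predicts that the two-point function is a single vacuum block in the boundary channel. We prove this only when one weight is $-b$ and the other is negative; see (6.1).

### 1.1 Outline of the proof

- **Step 1.** The Dirichlet measures are log-concave and increase with the boundary data (Section 2). We prove an upper bound on the mean field that is independent of the boundary data. It gives the limit on the disc (Section 3).
- **Step 2.** We encode the ZZ condition by a vector in the Liouville Hilbert space. Segal's gluing then gives the measure on every surface, and the one-point function extends to an entire function (Section 4).
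- **Step 3.** For finite $\lambda$, the BPZ equation holds up to a derivative with respect to the boundary data. Monotonicity forces this term to vanish as $\lambda\to\infty$ (Section 5).
- **Step 4.** The BPZ equation gives one shift equation for the one-point function. Log-concavity in $\alpha$ then determines the function, as in the Bohr–Mollerup theorem (Section 6).
- **Step 5.** The BPZ equations with many degenerate fields determine the boundary vector on all descendants. This yields the bootstrap (Section 7).
- **Step 6.** On a closed surface, the Gauss–Bonnet theorem shows that the mean volume density equals that of the maximal state. This forces local convergence (Section 8).

### 1.2 Related work

The invariant quantization of Liouville theory on a half-space goes back to D'Hoker and Jackiw [DJ]. Formula (1.1), the degenerate two-point function and the shift equation were found in [ZZ] from bootstrap assumptions. Perturbative checks are in [ZZ, MT]. For a recent physics treatment of Liouville theory on general surfaces see [CER], and for the global theory of conformal blocks see [BGKRX].

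Correlation inequalities for exponential interactions are classical [AH, GRS]. Our a priori bound is a probabilistic version of the estimate of Keller and Osserman [Ke, Os]. Shift equations are due to Teschner [Te], and their derivation by Gaussian integration by parts is due to [KRV1]. We compute descendants at very negative weights and continue analytically, as in [GKRV1, GKRV2, Wu].

## 2 The LCFT with Dirichlet boundary condition

### 2.1 Liouville states

Let $D\subset\mathbb C$ be a bounded smooth domain. Its Green function satisfies $G(x,y)=-\log|x-y|+\log\rho_D(x)+o(1)$ as $y\to x$. A harmonic function $u$ on $D$ is *admissible* if
$$I_D(u):=\int_De^{\gamma u}\rho_D^{\gamma^2/2}d^2x<\infty .$$
This integral is the mean total GMC mass of $X+u$. We define $\mathbb P_{D,u}$ for admissible $u$ as in the introduction.

For any function $h$, put $Z(h)=\mathbb E\exp(-\mu\int e^{\gamma h}dM_X)$. Jensen's inequality gives $Z(u)\ge e^{-\mu I_D(u)}$. For a signed measure $s$ with bounded potential $Gs$, Girsanov's theorem gives
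$$\mathbb E_{D,u}\,e^{(\phi,s)}=e^{(u,s)+G(s,s)/2}\,Z(u+Gs)/Z(u).\tag{2.1}$$
In the same way,
$$\Big\langle\prod_iV_{\alpha_i}(z_i)\Big\rangle_{D,u}=\mathcal C\,\frac{Z\big(u+\sum_i\alpha_iG(\cdot,z_i)\big)}{Z(u)},\qquad \mathcal C=\prod_ie^{\alpha_iu(z_i)}\rho_D(z_i)^{\alpha_i^2/2}\prod_{i<j}e^{\alpha_i\alpha_jG(z_i,z_j)}.\tag{2.2}$$
Moreover $\mathbb E_{D,u}M(dx)=\langle V_\gamma(x)\rangle_{D,u}d^2x$. By Gaussian integration by parts, the mean $m=\mathbb E_{D,u}\phi$ satisfies
$$m=u-\gamma\mu\int G(\cdot,x)\langle V_\gamma(x)\rangle_{D,u}d^2x,\qquad \nabla^2m=2\pi\gamma\mu\,\langle V_\gamma\rangle_{D,u}.\tag{2.3}$$

Let $D'\Subset D$ and let $\mathfrak h$ be the harmonic part of $\phi$ in $D'$. It is almost surely admissible. By the Markov property, the conditional law of $\phi|_{D'}$ given the field outside $D'$ is $\mathbb P_{D',\mathfrak h}$.

A **Liouville state** on a domain $\Omega$ is a probability measure on distributions whose restriction to each smooth $D\Subset\Omega$ is a mixture of measures $\mathbb P_{D,u}$ with $u$ admissible.

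We will reduce admissible data to smooth data using
$$\mathbb P_{r\mathbb D,u}\longrightarrow\mathbb P_{\mathbb D,u}\qquad(r\uparrow1),\tag{2.4}$$
which holds jointly for $\phi$ and $M$. To see this, condition the GMC of $X_{\mathbb D}+u$ on the zero boundary part $X_{r\mathbb D}$. On $r\mathbb D$ the result is $(\rho_{\mathbb D}/\rho_{r\mathbb D})^{\gamma^2/2}$ times the GMC of $X_{r\mathbb D}+u$. Hence the masses converge in $L^1$.

### 2.2 Correlation inequalities

**Lemma 2.1.** *The function $h\mapsto\log Z(h)$ is concave. Consequently*
$$\mathbb E_{D,u}\,e^{(\phi-m,s)}\le e^{G(s,s)/2},\qquad\langle V_\alpha(z)\rangle_{D,u}\le e^{\alpha m(z)}\rho_D(z)^{\alpha^2/2}.\tag{2.5}$$

*Proof.* For a regularized field, $\int e^{\gamma(X_\varepsilon+h)}$ is jointly convex in $(X,h)$. Prékopa's theorem [Pr, BL] gives concavity, which passes to the limit. For (2.5), bound $\log Z(u+Gs)$ in (2.1) by its tangent at $s=0$. ∎

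**Lemma 2.2.** *Let $u$ be continuous on $\overline D$, or let $D$ be a disc and $u$ admissible.*

1. *The measure $\mathbb P_{D,u}$ is stochastically increasing in $u$.*
2. *Let $s_1,s_2\in C_c^\infty(D)$ be both nonnegative or both nonpositive. Then*
$$1\le\frac{\mathbb E_{D,u}\,e^{(\phi,s_1+s_2)}}{\mathbb E_{D,u}\,e^{(\phi,s_1)}\ \mathbb E_{D,u}\,e^{(\phi,s_2)}}\le e^{G(s_1,s_2)}.\tag{2.6}$$
*The same holds for circle measures and for vertex operators at distinct points.*

*Proof.* By (2.4) we may take $u$ continuous. Let $\mathbb E_{u,s}$ be the expectation for $\mathbb P_{D,u}$ reweighted by $e^{(\phi,s)}$.

Approximate $X$ by the discrete GFF on a square lattice. The discrete field and its Wick exponential converge jointly in law to the GFF and its GMC; see [RV, §5] and [Sh]. The lattice measure has ferromagnetic pair interactions, and the Liouville term is a sum of one-site potentials. By Holley's inequality [Ho] it is stochastically increasing in $u$ and in $s$, and so is the limit. This proves part 1.

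For part 2, the logarithm of the ratio is $\int_0^1(\mathbb E_{u,s_1+\tau s_2}-\mathbb E_{u,\tau s_2})(\phi,s_2)\,d\tau$. The integrand is nonnegative by monotonicity in $s$. By integration by parts it equals
$$G(s_1,s_2)-\gamma\mu\,(\mathbb E_{u,s_1+\tau s_2}-\mathbb E_{u,\tau s_2})M(Gs_2).$$
This is at most $G(s_1,s_2)$, because $M$ is increasing in $\phi$. The last assertion follows by taking limits in (2.1). ∎

In particular, correlation functions whose weights are all negative decrease with $u$. We write $\mathbb P_\lambda$ and $\langle\cdot\rangle_\lambda$ when $D=\mathbb D$ and $u=\lambda$ is constant.

## 3 The LCFT on the pseudosphere

### 3.1 An a priori bound

**Proposition 3.1.** *There is $C=C(\gamma,\mu)$ such that for every $D$ and every admissible $u$,*
$$\mathbb E_{D,u}\phi(z)\le C-Q\log\operatorname{dist}(z,\partial D).$$

*Proof.* By the Markov property, scaling, (2.4) and Lemma 2.2, it suffices to bound $m(0)$ under $\mathbb P_\lambda$ uniformly in $\lambda$. The function $m$ is radial, and (2.3) gives
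$$\varrho\, m'(\varrho)=\gamma\mu\,\mathbb E_\lambda M(\varrho\mathbb D).\tag{3.1}$$

**1. A lower bound for the mass of a ball.** We claim that there is $a=a(\gamma,\mu)>0$ with the following property. If $B=B(z,r)\Subset\mathbb D$, $r\le1/16$, and $m\ge(Q+1)\log\frac1r$ on $B$, then $\mathbb E_\lambda M(B)\ge a$.

Let $\mathfrak h$ be the harmonic part of $\phi$ in $B$. Put
$$Y=\mathfrak h-\mathbb E_\lambda\mathfrak h,\qquad v=Y-Y(z)+Q\log\tfrac1r .$$
For the GFF, the variance of $\mathfrak h(z)$ is at most $\log\frac1r$, and that of $\mathfrak h(x)-\mathfrak h(z)$ is at most $\log(r/\rho_B(x))$. So (2.5) gives
$$\mathbb P_\lambda\big(Y(z)<-\log\tfrac1r\big)\le\sqrt r\le\tfrac14,\qquad\mathbb E_\lambda I_B(v)\le\pi r^{2-\gamma Q+\gamma^2/2}=\pi .$$
We also have $\mathbb E_\lambda\mathfrak h\ge(Q+1)\log\frac1r$. Hence, with probability at least $1/2$, both $\mathfrak h\ge v$ and $I_B(v)\le4\pi$.

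On this event, Lemma 2.2 and scaling give
$$\mathbb E_{B,\mathfrak h}M(B)\ge\mathbb E_{\mathbb D,\tilde v}M(\mathbb D)\ge\mathbb E\big[\mathsf Me^{-\mu\mathsf M}\big],\qquad\mathsf M=M_{X+\tilde v}(\mathbb D),$$
where $\tilde v(0)=0$ and $I_{\mathbb D}(\tilde v)\le4\pi$. Since $e^{\gamma\tilde v}$ is subharmonic, $\tilde v\le C$ on $\frac34\mathbb D$. Harnack's inequality then gives $\tilde v\ge-C$ on $\frac12\mathbb D$.

Thus $\mathsf M\ge e^{-\gamma C}M_X(\frac12\mathbb D)$, while $\mathbb E\mathsf M\le4\pi$. So $\mathsf M$ lies in a fixed compact subset of $(0,\infty)$ with probability at least $1/2$. This proves the claim.

**2. Blow-up.** Put $r(\varrho)=e^{-m(\varrho)/(Q+1)}$. Suppose that $\varrho\in[\frac14,\frac12]$ and $r=r(\varrho)\le1/16$. The annulus $\{\varrho<|x|<\varrho+2r\}$ contains at least $1/(2r)$ disjoint balls of radius $r$, and the claim applies to each of them.

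By (3.1), $m'\ge\gamma\mu a/(2r)$ on $[\varrho+2r,1)$. With $K=2+2/(\gamma\mu a)$, it follows that $m(\varrho+Kr)\ge m(\varrho)+1$ whenever $\varrho+Kr<1$.

Set $\varrho_0=\frac14$ and $\varrho_{j+1}=\varrho_j+Kr(\varrho_j)$. If $r(\varrho_0)$ is smaller than a constant depending only on $\gamma,\mu$, induction gives $r(\varrho_j)\le r(\varrho_0)e^{-j/(Q+1)}$ and $\varrho_j\le\frac12$ for all $j$. Then $m(\frac12)=\infty$, which contradicts $m\le\lambda$. Therefore $m(0)\le m(\frac14)\le C$. ∎

### 3.2 Compactness

**Lemma 3.2.** *Let $\mathbb P_n$ be Liouville states on planar domains $\Omega_n$ that eventually contain each compact subset of $\Omega$. Suppose that $1/M(B)$ is tight for some disc $B\Subset\Omega$. Then on each compact set the $\mathbb P_n$ are uniformly absolutely continuous with respect to the law of a GFF. A subsequence converges locally, and every limit is a Liouville state.*

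*Proof.* Take domains $B\Subset D''\Subset D'\Subset D\Subset\Omega$, and let $\mathfrak h$ be the harmonic part in $D'$. By (2.5) and Proposition 3.1, for all admissible $u$,
$$\mathbb E_{D,u}\,e^{\gamma\mathfrak h(x)}\le C\big(\rho_D(x)/\rho_{D'}(x)\big)^{\gamma^2/2}.$$
Hence $\mathbb E_nI_{D'}(\mathfrak h)\le C$. A bound on $I_{D'}(\mathfrak h)$ bounds $\mathfrak h$ from above on compact sets.

If in addition $\mathfrak h$ were very negative at one point, Harnack's inequality would make it very negative on $B$. Then $M(B)$ would be small with high probability. So the hypothesis implies that $\|\mathfrak h\|_{C^1}$ is tight on compact subsets of $D'$.

Finally, $\mathbb P_{D',\mathfrak h}$ is at most $e^{\mu I_{D'}(\mathfrak h)}$ times the law of $X_{D'}+\mathfrak h$. On $D''$, the latter has a Cameron–Martin density with respect to $X_{D'}$ whose $L^2$ norm is controlled by such a $C^1$ norm. This proves uniform absolute continuity.

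Local convergence of a subsequence follows from the Dunford–Pettis theorem. The identity $\mathbb E_n[O(\phi|_{D'})]=\mathbb E_n[\mathbb E_{D',\mathfrak h}O]$ passes to the limit. ∎

### 3.3 The maximal state

The measures $\mathbb P_\lambda$ increase with $\lambda$. By Lemma 3.2 they converge locally to a Liouville state $\mathbb P^{ZZ}$.

If $u$ is continuous on $\overline{\mathbb D}$, then $\mathbb P_{\mathbb D,u+\lambda}$ lies between $\mathbb P_{\lambda-\|u\|_\infty}$ and $\mathbb P_{\lambda+\|u\|_\infty}$, so it has the same limit. A Möbius map sends $\mathbb P_\lambda$ to a measure of this form. Hence $\mathbb P^{ZZ}$ is Möbius invariant.

Its mean is finite by Proposition 3.1. By invariance it equals a constant minus $Q\log(1-|z|^2)$. Monotone convergence in (2.3) gives
$$\mathbb E^{ZZ}M(dz)=\frac{2Q}{\pi\gamma\mu}\,\frac{d^2z}{(1-|z|^2)^2}.\tag{3.2}$$

For admissible $u$, the measure $\mathbb P_{r\mathbb D,u}$ is dominated by $\mathbb P^{ZZ}_{r\mathbb D}$, which is a dilation of $\mathbb P^{ZZ}$. By (2.4), $\mathbb P_{\mathbb D,u}$ is dominated by $\mathbb P^{ZZ}$. Therefore any Liouville state on $\mathbb D$ is dominated on $r\mathbb D$ by $\mathbb P^{ZZ}_{r\mathbb D}$. Letting $r\to1$ shows that it is dominated by $\mathbb P^{ZZ}$.

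**Lemma 3.3.** *Let $\mathbb P_n$ be Liouville states on $r_n\mathbb D$, where $r_n\to1$. If $\mathbb E_nM(f)\to\mathbb E^{ZZ}M(f)$ for all $f\in C_c(\mathbb D)$, then $\mathbb P_n\to\mathbb P^{ZZ}$ locally.*

*Proof.* Let $f\ge0$. The law of $M(f)$ under $\mathbb P_n$ is dominated by its law under $\mathbb P^{ZZ}_{r_n\mathbb D}$, and the difference of the means tends to zero. So $M$ converges in law to the ZZ volume measure, and Lemma 3.2 applies.

Any limit is locally absolutely continuous with respect to the GFF. The GFF is a local measurable function of its GMC [BSS], so the law of $M$ determines the limit. ∎

*Proof of Theorem 1.1(2).* Only uniqueness remains. An invariant state with integrable field has mean equal to a constant minus $Q\log(1-|z|^2)$. By (2.3) it satisfies (3.2). Apply Lemma 3.3 to a constant sequence. ∎

## 4 The ZZ boundary state

### 4.1 The spectral resolution and the amplitudes

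We use the following results of [GKRV1, GKRV2, BGKRV]. Facts (F1)–(F3) are also recalled in [Wu, §4].

Write a field on $\mathbb T$ as $\tilde\varphi=c+\varphi$, with $\varphi=\sum_{n\ne0}\varphi_ne^{in\theta}$. Let $\mu_0=dc\otimes\mathbb P_{\mathbb T}$, where $\mathbb P_{\mathbb T}$ is the law of the circle GFF. Put $L^2=L^2(\mu_0)$ and $c_-=\min(c,0)$. Let $P\tilde\varphi$ be the harmonic extension to $\mathbb D$, and let $\mathbb E_{\tilde\varphi}$ be the expectation for $X_{\mathbb D}+P\tilde\varphi$.

**(F1)** The Hamiltonian is self-adjoint, and
$$e^{-t\mathbf H}f=e^{-Q^2t/2}\,\mathbb E\big[f(\tilde\varphi_t)e^{-\mu M(\mathbb A_t)}\big].$$
Here $\tilde\varphi_t$ is the GFF on the half-cylinder started from $\tilde\varphi$.

**(F2)** The free descendants $\Psi^0_{\alpha,\nu,\tilde\nu}=\mathbf L^0_{-\nu}\tilde{\mathbf L}^0_{-\tilde\nu}e^{(\alpha-Q)c}$ are indexed by pairs of Young diagrams. For $\alpha$ outside a discrete set, those with $(|\nu|,|\tilde\nu|)=(k,k')$ form a basis of the space of Wick polynomials of level $(k,k')$ in the $\varphi_n$, multiplied by $e^{(\alpha-Q)c}$.

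The eigenstates $\Psi_{\alpha,\nu,\tilde\nu}$ of $\mathbf H$ are holomorphic in $\alpha\in\mathbb C$, with values in $e^{-\beta c_-}L^2$ for $\beta>|Q-\operatorname{Re}\alpha|$. For sufficiently negative real $\alpha$,
$$\Psi_{\alpha,\nu,\tilde\nu}=\lim_{s\to\infty}e^{s(2\Delta_\alpha+|\nu|+|\tilde\nu|)}e^{-s\mathbf H}\Psi^0_{\alpha,\nu,\tilde\nu}.\tag{4.1}$$
For real $\alpha<Q$, the primary state is $\Psi_\alpha=e^{-Qc}\,\mathbb E_{\tilde\varphi}[V_\alpha(0)e^{-\mu M(\mathbb D)}]$.

**(F3)** Let $F_\alpha$ be the Gram matrix of the Verma module of weight $\Delta_\alpha$. For $f,f'\in e^{\delta c_-}L^2$ with $\delta>0$,
$$\langle f|f'\rangle=\frac1{2\pi}\sum\int_0^\infty\langle f|\Psi_{Q+iP,\nu,\tilde\nu}\rangle\langle\Psi_{Q+iP,\nu',\tilde\nu'}|f'\rangle\,F^{-1}_{Q+iP}(\nu,\nu')F^{-1}_{Q+iP}(\tilde\nu,\tilde\nu')\,dP .$$

**(F4)** Consider a surface with $k$ parametrized boundary circles, a metric that is cylindrical near them, and insertions of weights $\alpha_i<Q$. Its amplitude $\mathcal A$ is a positive function of the $k$ boundary fields.

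Amplitudes compose under gluing, with a factor $(\sqrt2\pi)^{-1}$ for each circle as long as some boundary remains. The amplitude of $\mathbb A_t$ is the kernel of $\sqrt2\pi\,e^{c_Lt/12}e^{-t\mathbf H}$. For every $R>0$,
$$\mathcal A\le C_R\,e^{(\sum\alpha_i-Q\chi)\bar c_--R\bar c_+-a\sum_j(c_j-\bar c)^2}A(\varphi_1,\dots,\varphi_k).\tag{4.2}$$
Here $\chi$ is the Euler characteristic, $\bar c$ is the average of the $c_j$, $a>0$, and $A\in L^2(\mathbb P_{\mathbb T}^{\otimes k})$.

### 4.2 Convergence of the boundary state

For smooth $u$ on $\mathbb T$, let $K_t^u$ be the kernel of $e^{-t\mathbf H}$ given by (F1), with the field started from $u$. Define
$$\mathsf B_t^u=K_t^u/\Psi_0(u).$$
Then $\mathsf B^u_{t+s}=e^{-s\mathbf H}\mathsf B_t^u$.

In the coordinate $z=e^{-t+i\theta}$, the constant mode of the field acquires the drift $-Q$. Removing it by Girsanov's theorem and using the Markov property, we find that $\mathsf B_t^u\Psi_0\,\mu_0$ is the law under $\mathbb P_{\mathbb D,u}$ of the trace on $\{|z|=e^{-t}\}$. More generally, for $|z_i|<e^{-t}$,
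$$\Big\langle\prod_iV_{\alpha_i}(z_i)\Big\rangle_{\mathbb D,u}=e^{2t\sum\Delta_{\alpha_i}}\int\mathsf B_t^u\ e^{-Qc}\,\mathbb E_{\tilde\varphi}\Big[\prod_iV_{\alpha_i}(e^tz_i)\,e^{-\mu M(\mathbb D)}\Big]d\mu_0 .\tag{4.3}$$

**Proposition 4.1.** *For all $t>0$ and $\beta\ge0$, the functions $\mathsf B_t^{u+\lambda}$ converge weakly in $e^{\beta c_-}L^2$ as $\lambda\to\infty$. The limit $\mathsf B_t$ is nonnegative, nonzero and independent of $u$.*

*Proof.* Put $f_\lambda=\mathsf B_t^{u+\lambda}/\|\mathsf B_t^{u+\lambda}\|_2$ for $\lambda\ge0$. Consider the Dirichlet measure on $\mathbb A_{2t}$ with data $u+\lambda$ at both ends. The law of its trace on the middle circle is $f_\lambda^2\mu_0$.

By Lemmas 2.2 and 3.2, these laws are uniformly absolutely continuous with respect to a fixed probability measure. That measure is absolutely continuous with respect to $\Psi_0^2\mu_0$. The set $\{f_\lambda>K\Psi_0\}$ has $\Psi_0^2\mu_0$-measure at most $K^{-2}$. So there is $K$, independent of $\lambda$, such that
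$$\frac12\le\int_{\{f_\lambda\le K\Psi_0\}}f_\lambda^2\,d\mu_0\le K\int f_\lambda\Psi_0\,d\mu_0=\frac K{\|\mathsf B_t^{u+\lambda}\|_2}.$$
This bounds the $L^2$ norms.

The mean of $c$ under $f_\lambda^2\mu_0$ increases with $\lambda$. So (2.5) bounds $\int e^{-2\beta c}f_\lambda^2\,d\mu_0$, and the weighted norms are bounded as well.

By Section 3.3, the probability measures $\mathsf B_t^{u+\lambda}\Psi_0\mu_0$ converge on every measurable set, to a limit independent of $u$. Since $\Psi_0>0$, this identifies the weak limit. ∎

It follows that $\langle V_\alpha(0)\rangle_\lambda$ converges to
$$U(\alpha):=e^{2t\Delta_\alpha}\int\mathsf B_t\Psi_\alpha\,d\mu_0,\tag{4.4}$$
together with all its derivatives in $\alpha$. The function $U$ is entire and is positive on $(-\infty,Q)$. It satisfies $U(0)=1$. By (3.2), $U(\gamma)=2Q/(\pi\gamma\mu)$.

### 4.3 Proof of Theorem 1.1(1)

Choose cylindrical collars at the $k$ boundary circles of $\Sigma$. Let $\Sigma_t$ be the surface obtained by removing collars of length $t$. Take $t$ so small that $\Sigma_t$ contains the insertions and the support of a given bounded observable $O$.

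The gluing formula is an instance of the Markov property, and so it applies to smooth boundary data. It gives
$$\Big\langle O\prod_iV_{\alpha_i}(z_i)\Big\rangle_{\Sigma,u+\lambda}=\frac{\int\mathcal A_{\Sigma_t}\big(O\prod V_{\alpha_i}\big)\ \bigotimes_j\mathsf B_t^{u_j+\lambda}\ d\mu_0^{\otimes k}}{\int\mathcal A_{\Sigma_t}(1)\ \bigotimes_j\mathsf B_t^{u_j+\lambda}\ d\mu_0^{\otimes k}} .$$
By (4.2), both amplitudes belong to $(e^{-\beta c_-}L^2)^{\otimes k}$ for large $\beta$. By Proposition 4.1, both integrals converge to limits independent of $u$. The limit of the denominator is positive.

The limits without insertions are consistent probability measures, and they define $\mathbb P^{ZZ}_\Sigma$. Amplitudes with regularized insertions converge pointwise and obey the same bound (4.2). So the limits with insertions are the correlation functions of $\mathbb P_\Sigma^{ZZ}$. ∎

## 5 The BPZ equation in the upper half-plane

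We map $\mathbb D$ to $\mathbb H$, sending $0$ to $i$. Then $G(x,y)=\log\frac{|x-\bar y|}{|x-y|}$ and $\rho(x)=2\operatorname{Im}x$. The constant $\lambda$ becomes
$$u(x)=\lambda+Q\log2-2Q\log|x+i| .$$
Put $\sigma=e^{\gamma u}\rho^{\gamma^2/2}$.

Let $x_0=z$ have weight $a_0=-b$, and let $x_1,\dots,x_n$ have weights $a_1,\dots,a_n$. Set $Y=(z-\bar z)^{-1}$ and
$$\mathfrak v_x=\frac{\partial_x}{z-x}+\frac{\partial_{\bar x}}{z-\bar x},\qquad\mathcal D=b^{-2}\partial_z^2+Y\partial_{\bar z}+\Delta_{-b}Y^2+\sum_{j\ge1}\big(\mathfrak v_{x_j}+\Delta_{a_j}\operatorname{div}\mathfrak v(x_j)\big).$$

**Proposition 5.1.** *Suppose that all weights are negative. Then, in the sense of distributions on the set of distinct points,*
$$\mathcal D\,\Big\langle\prod_{j=0}^nV_{a_j}(x_j)\Big\rangle^{ZZ}=0 .$$

### 5.1 The free field

Put $\kappa(x)=\partial_zG(z,x)$. Direct computation gives
$$(\mathfrak v_x+\mathfrak v_y)G(x,y)=-2\kappa(x)\kappa(y),\qquad\mathfrak v\log\rho=\tfrac12\operatorname{div}\mathfrak v-2\kappa^2,\qquad(\mathfrak v_x+Y\partial_{\bar z})G(z,x)=\partial_z\kappa-Y\kappa .\tag{5.1}$$
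Let $\mathcal C$ be the free correlation function in (2.2), and put $J=\sum_{j\ge1}a_j\kappa(x_j)$. For arbitrary real $a_1,\dots,a_n$, (5.1) yields
$$\begin{aligned}\frac{\mathcal D\mathcal C}{\mathcal C}={}&\big(\partial u(z)+J-\tfrac b2Y\big)^2-b^{-1}\partial^2u(z)-Q\,\partial_zJ+bYJ-J^2-bY\bar\partial u(z)\\&-\big(1+\tfrac54b^2\big)Y^2+\sum_{j\ge1}a_j\big(\mathfrak vu+\tfrac Q2\operatorname{div}\mathfrak v\big)(x_j).\end{aligned}$$
Our function $u$ satisfies $Q\partial^2u=(\partial u)^2$. The expression therefore reduces to
$$\mathcal D\mathcal C=\mathcal C\sum_{j\ge0}a_jw(x_j),\qquad w(x)=\frac{\partial u(x)-\partial u(z)}{z-x}+\frac{\bar\partial u(x)+\partial u(z)}{z-\bar x}+\frac Q{(z-\bar x)^2}.\tag{5.2}$$
The function $w$ is harmonic on $\mathbb H$ and continuous on $\overline{\mathbb H}\cup\{\infty\}$. It satisfies $w(i)=0$.

Write $\delta_w$ for the derivative with respect to $u$ in the direction $w$, extended complex linearly. Then (5.2) reads $\mathcal D\mathcal C=\delta_w\mathcal C$.

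### 5.2 Gaussian integration by parts

**Lemma 5.2.** *Let $M=M_{X+u}$ and let $f\in C_c^\infty(\mathbb H\setminus\{z\})$ be nonnegative. Then*
$$\mathbb E\Big[e^{-M(f)}\Big(M\big(\sigma^{-1}\operatorname{div}(f\sigma\mathfrak v)\big)+\gamma^2M(\kappa f)^2\Big)\Big]=0 .$$

*Proof.* Mollify $X$ with a radial kernel, and let $G_\varepsilon$ be the resulting covariance. Put $e_\varepsilon=e^{\gamma X_\varepsilon-\gamma^2\mathbb EX_\varepsilon^2/2}$ and $M_\varepsilon=\sigma e_\varepsilon\,d^2x$.

Start from $\int\operatorname{div}(f\sigma e_\varepsilon\mathfrak v)\,d^2x=0$. Multiply by $e^{-M_\varepsilon(f)}$ and take expectations. The term containing $\mathfrak ve_\varepsilon$ is computed by differentiating in $x$ the identity $\mathbb E[e_\varepsilon(x)O(X_\varepsilon)]=\mathbb E\,O(X_\varepsilon+\gamma G_\varepsilon(x,\cdot))$. It equals
$$-\frac{\gamma^2}2\,\mathbb E\Big[e^{-M_\varepsilon(f)}\iint(\mathfrak v_x+\mathfrak v_y)G_\varepsilon(x,y)\,f(x)f(y)\,M_\varepsilon(dx)M_\varepsilon(dy)\Big].$$
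The kernel is bounded uniformly in $\varepsilon$, because $\mathfrak v$ is Lipschitz on the support of $f$. By (5.1) it equals $-2\kappa(x)\kappa(y)$ when $|x-y|>2\varepsilon$.

The measure $M$ has no atoms, $M_\varepsilon(f)^2e^{-M_\varepsilon(f)}$ is bounded, and $M_\varepsilon\to M$ in $L^1$ on test functions. So we may let $\varepsilon\to0$. ∎

### 5.3 Proof of Proposition 5.1

**1. The identity at finite $\lambda$.** Put $W=\exp\big(\gamma\sum_{j\ge0}a_jG(\cdot,x_j)\big)$. The unnormalized correlation function is $\mathcal Z=\mathcal C\,\mathbb Ee^{-\mu M(W)}$. We claim that
$$\mathcal D\mathcal Z=\delta_w\mathcal Z .\tag{5.3}$$

Let $\chi$ be a product of smooth cutoffs at scale $\delta$. One vanishes near the boundary in the disc coordinate. The others vanish near the points $x_j$ and move with them. We choose them so that $|\partial_z\chi|^2\le C\delta^{-2}\chi$. With $L=\mu M(\chi W)$,
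$$\mathcal D(\mathcal Ce^{-L})=e^{-L}\Big[\mathcal D\mathcal C-\mu M\big(\mathcal D(\mathcal C\chi W)-\chi W\mathcal D\mathcal C\big)+b^{-2}\mathcal C(\partial_zL)^2\Big].$$
Apply (5.2) with one more point, of weight $\gamma$. Since $\Delta_\gamma=1$, we obtain
$$\mathcal D(\mathcal CW)-W\mathcal D\mathcal C=\mathcal C\big(\gamma wW-\sigma^{-1}\operatorname{div}(W\sigma\mathfrak v)\big).$$
Also $\partial_zW=-\gamma b\kappa W$. Up to terms containing derivatives of $\chi$, we get
$$(\mathcal D-\delta_w)(\mathcal Ce^{-L})=\mathcal Ce^{-L}\Big[\mu M\big(\sigma^{-1}\operatorname{div}(\chi W\sigma\mathfrak v)\big)+\gamma^2\mu^2M(\kappa\chi W)^2\Big].$$
The right side has mean zero by Lemma 5.2.

The terms containing derivatives of $\chi$ tend to zero in mean, locally uniformly in the points:

- Near the boundary, $\mathfrak v$ is smooth and tangent to the circle, so $\mathfrak v\chi$ is bounded. The error is at most a constant times the mean mass of a collar of width $2\delta$.
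- Near $x_j$ with $j\ge1$, only first derivatives occur and $W\le1$. The error is $O(\delta)$.
- Near $z$, put $L'=M(W1_{B(z,2\delta)})$. The linear terms are at most $C\delta^{-2}L'$. By the Cauchy–Schwarz inequality, the quadratic terms are at most $C\delta^{-2}L'Le^{-L}\le C\delta^{-2}L'$. Since $W\le C|x-z|^{\gamma b}$, the error is $O(\delta^{\gamma b})$.

Letting $\delta\to0$ proves (5.3) in the sense of distributions.

By rotation invariance in the disc and the mean value property,
$$\delta_w\log Z(u)=-\gamma\mu\,w(i)\,\mathbb E_\lambda M(\mathbb H)=0 .$$
So the normalized function $\mathcal G_\lambda=\langle\prod V_{a_j}(x_j)\rangle_\lambda$ also satisfies $\mathcal D\mathcal G_\lambda=\delta_w\mathcal G_\lambda$.

**2. The limit $\lambda\to\infty$.** The correlation function decreases with $u$. Apply this in the directions $\|w\|_\infty\pm\operatorname{Re}w$ and $\|w\|_\infty\pm\operatorname{Im}w$. We find $|\delta_w\mathcal G_\lambda|\le-2\|w\|_\infty\partial_\lambda\mathcal G_\lambda$. Hence
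$$\Big|\mathcal D\int_\lambda^{\lambda+1}\mathcal G_{\lambda'}\,d\lambda'\Big|\le2\|w\|_\infty\,(\mathcal G_\lambda-\mathcal G_{\lambda+1}).$$
The functions $\mathcal G_\lambda$ are locally bounded and decrease to the ZZ correlation function. So the right side tends to zero in $L^1_{\rm loc}$. ∎

## 6 Proof of the ZZ formula

Fix $\alpha<0$. By Möbius invariance, $\langle V_\alpha(z)\rangle^{ZZ}=U(\alpha)(1-|z|^2)^{-2\Delta_\alpha}$. Define
$$R(x)=\frac{\langle V_{-b}(z)V_\alpha(0)\rangle^{ZZ}}{\langle V_{-b}(z)\rangle^{ZZ}\langle V_\alpha(0)\rangle^{ZZ}},\qquad x=|z|^2 .$$

**1. The degenerate two-point function.** For $n=1$, Proposition 5.1 is the usual four-point BPZ equation in the variables $z,\bar z,x_1,\bar x_1$. Their cross-ratio is $x$. It reduces to the Riemann equation for $R$ with the following exponents:

- $b\alpha/2$ and $bQ-b\alpha/2$, at $x=0$ and at $x=\infty$;
- $0$ and $-1-2b^2$, at $x=1$.

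By (2.6), $1\le R(x)\le x^{b\alpha/2}$. So $R(x)\to1$ as $x\to1$. This selects the solution
$$R(x)=x^{b\alpha/2}\,{}_2F_1(b\alpha,1+b^2;2+2b^2;1-x).\tag{6.1}$$

**2. The shift equation.** Take the limit $\lambda\to\infty$ in (4.3). Dominated convergence then shows that $|z|^{-b\alpha}\langle V_{-b}(z)V_\alpha(0)\rangle^{ZZ}\to U(\alpha-b)$ as $z\to0$. Gauss's formula for ${}_2F_1$ at $1$ gives
$$\frac{U(\alpha-b)}{U(\alpha)}=U(-b)\,\frac{\Gamma(2+2b^2)}{\Gamma(1+b^2)}\cdot\frac{\Gamma\big(b(Q-\alpha)\big)}{\Gamma\big(b(Q-\alpha)+1+b^2\big)} .$$
By (1.1), $U_{ZZ}$ satisfies the same equation up to a constant factor. Therefore, on $(-\infty,0)$,
$$\log U(\alpha)=\log U_{ZZ}(\alpha)+k\alpha+p(\alpha),$$
where $k$ is a constant and $p$ is $b$-periodic.

**3. Uniqueness.** We have $\langle V_\alpha(0)\rangle_\lambda=e^{\alpha\lambda}Z(\lambda+\alpha G(\cdot,0))/Z(\lambda)$. By Lemma 2.1, $\log U$ is concave. On the other hand, $(\log U_{ZZ})''(\alpha)\to0$ as $\alpha\to-\infty$.

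Shifting $\alpha$ by multiples of $b$, we conclude that $p''\le0$. A concave periodic function is constant.

Both $U$ and $U_{ZZ}$ are entire and equal $1$ at $\alpha=0$. Hence $U(\alpha)=e^{k\alpha}U_{ZZ}(\alpha)$ on $\mathbb C$. Finally, (1.1) gives $U_{ZZ}(\gamma)=Q/(\pi b\mu)$, and this equals $U(\gamma)$ by (3.2). So $k=0$, and Theorem 1.2 is proved. ∎

## 7 The conformal bootstrap formula with ZZ boundaries

### 7.1 Descendants

The next result identifies $\mathsf B_t$ as a superposition of Ishibashi states [Is].

**Proposition 7.1.** *For all $\alpha\in\mathbb C$ and all Young diagrams $\nu,\tilde\nu$,*
$$\int\mathsf B_t\,\Psi_{\alpha,\nu,\tilde\nu}\,d\mu_0=e^{-t(2\Delta_\alpha+|\nu|+|\tilde\nu|)}\,U_{ZZ}(\alpha)\,F_\alpha(\nu,\tilde\nu).$$

*Proof.* Fix $N\ge\max(1,|\nu|+|\tilde\nu|)$. By analyticity we may take $\alpha$ real, very negative, and outside the exceptional set of (F2).

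We insert the weight $\alpha_0=\alpha+Nb$ at $0$ and the weight $-b$ at $z_1,\dots,z_N$. We may assume that $-\gamma\alpha_0\ge N+1$. Put $|\mathbf z|=\max|z_i|$ and
$$\Pi(\mathbf z)=\prod_i|z_i|^{b\alpha_0}\prod_{i<j}|z_i-z_j|^{-b^2}.$$
By Girsanov's theorem, $e^{-Qc}\mathbb E_{\tilde\varphi}[V_{\alpha_0}(0)\prod V_{-b}(z_i)e^{-\mu M(\mathbb D)}]=\Pi\,\Phi$, where
$$\Phi(\mathbf z)=\Phi^0(\mathbf z)\,\mathbb E_{\tilde\varphi}e^{-\mu M(W_{\mathbf z})},\qquad\Phi^0(\mathbf z)=e^{(\alpha-Q)c}:\!e^{-b\sum P\varphi(z_i)}\!:,\qquad W_{\mathbf z}(x)=|x|^{-\gamma\alpha_0}e^{-\gamma b\sum G(x,z_i)} .$$

The first $N$ power sums of $\mathbf z$ are algebraically independent. So the Taylor coefficients of $\Phi^0$ of bidegree $(k,k')$, with $k+k'\le N$, span the free descendants of level $(k,k')$.

Let $\Phi^0_{\le N}$ be the Taylor polynomial of degree $N$. Let $\mathcal P$ be the linear map $\Psi^0_{\alpha,\nu,\tilde\nu}\mapsto\Psi_{\alpha,\nu,\tilde\nu}$.

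**1. Taylor expansion.** We claim that in $e^{-\beta c_-}L^2$, for large $\beta$,
$$\Phi(\mathbf z)=\mathcal P\Phi^0_{\le N}(\mathbf z)+O(|\mathbf z|^{N+1}).\tag{7.1}$$

For $\delta=e^{-s}\le\frac12$, define $\Phi_\delta$ like $\Phi$, but using the measure $\omega=1_{\{|x|>\delta\}}W_{\mathbf z}M$. For $|\mathbf z|\le\delta/2$ and $|x|>\delta$, a derivative of $W_{\mathbf z}$ of order $j$ is at most $C|x|^{-j}W_{\mathbf z}$.

If $j_1+\dots+j_r\le N+1$, Hölder's inequality and the bound $W_{\mathbf z}\le|x|^{N+1}$ give
$$\prod_{m=1}^r\omega(|x|^{-j_m})\le\omega(1)^{r-1}\omega(|x|^{-N-1})\le C\,\omega(1)^{r-1}\big(\omega(1)+M(\tfrac12\mathbb D)\big).$$
The factor $e^{-\mu\omega(1)}$ absorbs the powers of $\omega(1)$. Moreover, $\mathbb E_{\tilde\varphi}M(\frac12\mathbb D)$ is $e^{\gamma c}$ times a function of $\varphi$ that has all moments. So the derivatives of $\Phi_\delta$ of order $N+1$ are bounded in the weighted space, uniformly in $\delta$. Likewise $\Phi-\Phi_\delta=O(\delta^{N+1})$.

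Let $T_\delta$ be the Taylor polynomial of $\Phi_\delta$ of degree $N$. We have shown that $\Phi-T_\delta=O(\delta^{N+1})$ for $|\mathbf z|\le\delta/2$. Hence the coefficients of degree $j$ of $T_\delta-T_{\delta/2}$ are $O(\delta^{N+1-j})$. Summing over dyadic $\delta$ gives $\Phi=\lim_{\delta\to0}T_\delta+O(|\mathbf z|^{N+1})$.

By the Markov property, $\Phi_\delta(\mathbf z)=e^{2s\Delta_\alpha}e^{-s\mathbf H}\Phi^0(\mathbf z/\delta)$. So (4.1) identifies the limit of $T_\delta$, and (7.1) follows.

**2. Two solutions of the BPZ system.** Define two linear forms on the free descendants by
$$\mathcal B(\Psi^0_{\alpha,\nu,\tilde\nu})=e^{t(2\Delta_\alpha+|\nu|+|\tilde\nu|)}\int\mathsf B_t\Psi_{\alpha,\nu,\tilde\nu}\,d\mu_0,\qquad\mathcal I(\Psi^0_{\alpha,\nu,\tilde\nu})=F_\alpha(\nu,\tilde\nu).$$
By (4.3) and (7.1), the ZZ correlation function is $\Pi\cdot\big(\mathcal B(\Phi^0_{\le N})+O(|\mathbf z|^{N+1})\big)$.

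We transport Proposition 5.1 to the disc and use Möbius invariance to remove the derivatives at $0$. For each $i$, the correlation function is then annihilated by $\mathcal D_i^0+\mathcal D_i^1$, where
$$\mathcal D_i^0=\frac{\partial_{z_i}^2}{b^2}-\frac{\partial_{z_i}}{z_i}+\frac{\Delta_{\alpha_0}}{z_i^2}+\sum_{j\ne i}\Big(\frac{z_j\,\partial_{z_j}}{z_i(z_i-z_j)}+\frac{\Delta_{-b}}{(z_i-z_j)^2}\Big),\tag{7.2}$$
$$\mathcal D_i^1=\sum_{m\ge1}z_i^{m-2}\,\bar\ell_m,\qquad\bar\ell_m=\sum_j\big(\bar z_j^{m+1}\partial_{\bar z_j}+(m+1)\Delta_{-b}\bar z_j^m\big).\tag{7.3}$$

The vector $\Pi\Phi^0$ is a product of free vertex operators applied to $e^{(\alpha_0-Q)c}$. These operators are primary, and the one of weight $-b$ has a null vector at level two. As formal series, these two standard free field identities read
$$\tilde{\mathbf L}^0_m(\Pi\Phi^0)=\bar\ell_m(\Pi\Phi^0)\quad(m\ge1),\qquad\Big(\mathcal D_i^0+\sum_{m\ge1}z_i^{m-2}\mathbf L^0_{-m}\Big)(\Pi\Phi^0)=0 .\tag{7.4}$$
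By the definition of the Gram matrix, $\mathcal I\circ\mathbf L^0_{-m}=\mathcal I\circ\tilde{\mathbf L}^0_m$. So $\Pi\,\mathcal I(\Phi^0)$ is a formal solution of the same system.

**3. Uniqueness.** By Theorem 1.2, the polynomial $(\mathcal B-U_{ZZ}(\alpha)\mathcal I)(\Phi^0_{\le N})$ has no constant term. Suppose that it is nonzero, and let $h$ be its homogeneous part of lowest degree. By rotation invariance, $h$ has bidegree $(k,k)$ for some $k\ge1$.

The operator $z_i^2\mathcal D_i^0$ preserves the degree, and $z_i^2\mathcal D_i^1$ raises it. Rescaling $\mathbf z$ towards $0$ therefore gives $\mathcal D_i^0(\Pi h)=0$.

A computation from (7.2) shows that
$$\Pi^{-1}z_i^2\mathcal D_i^0\,\Pi=\frac{\alpha_0}b\,z_i\partial_{z_i}+\mathcal K_i,$$
where $\mathcal K_i$ does not depend on $\alpha_0$. Summing over $i$ gives $(\alpha_0k/b)h+\sum_i\mathcal K_ih=0$.

The polynomial $h$ lies in a fixed finite-dimensional space. So this equation forces $h=0$ when $|\alpha_0|$ is large, which is a contradiction. Since the coefficients of $\Phi^0_{\le N}$ span the descendants of total level at most $N$, we obtain $\mathcal B=U_{ZZ}(\alpha)\mathcal I$ on them. ∎

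### 7.2 The bootstrap on a general surface

Proposition 7.1 and (F3) give, for $f\in e^{\delta c_-}L^2$,
$$\int f\,\mathsf B_t\,d\mu_0=\frac1{2\pi}\int_0^\infty U_{ZZ}(Q+iP)\sum_{|\nu|=|\tilde\nu|}e^{-2t(\Delta_{Q+iP}+|\nu|)}F^{-1}_{Q+iP}(\nu,\tilde\nu)\,\langle f|\Psi_{Q+iP,\nu,\tilde\nu}\rangle\,dP .\tag{7.5}$$

For a surface $\Sigma$ with $k$ boundary circles and with insertions, define
$$\mathcal A^{ZZ}_\Sigma=e^{kc_Lt/12}\int\mathcal A_{\Sigma_t}\,\mathsf B_t^{\otimes k}\,d\mu_0^{\otimes k}.$$
By (F4) this does not depend on $t$. By Section 4.3, it is the ZZ correlation function multiplied by the value of $\mathcal A_\Sigma^{ZZ}$ without insertions.

Assume that $\sum\alpha_i>Q\chi(\Sigma)$. Then (4.2) allows us to apply (7.5) in each variable. We obtain the bootstrap formula
$$\mathcal A^{ZZ}_\Sigma=\int_{\mathbb R_+^k}\sum_{\boldsymbol\nu,\tilde{\boldsymbol\nu}}\Big\langle\mathcal A_{\Sigma_t}\Big|\bigotimes_j\Psi_{Q+iP_j,\nu_j,\tilde\nu_j}\Big\rangle\prod_{j=1}^kU_{ZZ}(Q+iP_j)\,e^{-2t(\Delta_{Q+iP_j}+|\nu_j|-\frac{c_L}{24})}F^{-1}_{Q+iP_j}(\nu_j,\tilde\nu_j)\,\frac{dP_j}{2\pi}.\tag{7.6}$$
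The remaining matrix elements belong to the bulk theory. In [GKRV2] they are expressed through DOZZ constants and conformal block coefficients, using a pants decomposition.

### 7.3 Proof of Theorem 1.3

For part 2, combine (4.3) and (7.5) with the following formula of [GKRV1, §7]. If $f=e^{-Qc}\mathbb E_{\tilde\varphi}[V_{\alpha_1}(0)V_{\alpha_2}(z)e^{-\mu M(\mathbb D)}]$, then
$$\langle f|\Psi_{Q+iP,\nu,\tilde\nu}\rangle=\tfrac12C^{\rm DOZZ}_{\gamma,\mu}(\alpha_1,\alpha_2,Q-iP)\,v(\nu)v(\tilde\nu)\,|z|^{2(\Delta_{Q+iP}-\Delta_{\alpha_1}-\Delta_{\alpha_2}+|\nu|)}$$
for $|\nu|=|\tilde\nu|$. The coefficients $v$ are those which define the block $\mathcal F_P(x)=\sum x^{|\nu|}v(\nu)F^{-1}_{Q+iP}(\nu,\tilde\nu)v(\tilde\nu)$.

For part 1, we have $\Psi_0(\lambda)=e^{-Q\lambda}Z_{\mathbb D}(\lambda)$. By (F1) and Mehler's formula,
$$\|K^\lambda_{t/2}\|_2^2=e^{-Q^2t/2}(2\pi t)^{-1/2}\prod_{n\ge1}(1-e^{-2nt})^{-1}\,Z_{\mathbb A_t}(\lambda).$$
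Next, $\|\mathsf B^\lambda_{t/2}\|_2^2=\langle\mathsf B^\lambda_{t/4}|e^{-t\mathbf H/2}\mathsf B^\lambda_{t/4}\rangle$. This converges to $\|\mathsf B_{t/2}\|_2^2$, by Proposition 4.1 and the bound (4.2) for the annulus.

Formula (7.5) and Proposition 7.1 give
$$\|\mathsf B_{t/2}\|_2^2=\frac1{2\pi}\prod_{n\ge1}(1-e^{-2nt})^{-1}\int_0^\infty|U_{ZZ}(Q+iP)|^2e^{-t(Q^2+P^2)/2}dP .$$
This proves the first equality. The second is a Gaussian integral, because
$$|U_{ZZ}(Q+iP)|^2=\pi^{-2}\mathcal N^2\sinh(\pi bP)\sinh(\pi P/b).\qquad∎$$

## 8 The Liouville partition function in large genus

In this section, vertex operators and circle averages are those of the scalar field in the hyperbolic metric. The ZZ one-point function is then the constant
$$\hat U(\alpha)=4^{-\Delta_\alpha}U_{ZZ}(\alpha),\qquad\text{with}\quad\hat U(\gamma)=\frac Q{2\pi\gamma\mu}.$$
We write $\mathbb E_n$ for the expectation under $\mathbb P_{\Sigma_n}$, and $\operatorname{av}$ for the average over $x\in\Sigma_n$.

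### 8.1 Proof of Theorem 1.4(1)

By the Markov property, the field seen from $x$ is a Liouville state on $r(x)\mathbb D$, where $r(x)=\tanh(\operatorname{inj}(x)/2)$. Maximality gives $\langle V_\gamma(x)\rangle\le\hat U(\gamma)\,r(x)^{-2}$. The right side is bounded and tends to $\hat U(\gamma)$ in probability.

On the other hand, shifting $c$ in (1.2) gives $\gamma\mu\,\mathbb E_nM(\Sigma_n)=Q(2\mathbf g_n-2)$. In other words, $\operatorname{av}\langle V_\gamma(x)\rangle=\hat U(\gamma)$. Together these two facts imply
$$\operatorname{av}\,\big|\langle V_\gamma(x)\rangle-\hat U(\gamma)\big|^2\longrightarrow0 .\tag{8.1}$$
So the hypothesis of Lemma 3.3 holds in probability with respect to $x_n$, and local convergence follows.

For the correlation functions, condition on the field outside small disjoint discs around the insertions. If the weights lie in $[0,Q)$, the conditional expectation is a bounded local observable, by (2.5) and Proposition 3.1. ∎

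By bounded convergence, we also get
$$\operatorname{av}\langle V_\alpha(x)\rangle\longrightarrow\hat U(\alpha)\qquad(0\le\alpha<Q).\tag{8.2}$$

### 8.2 The first two moments

Put $:\!\phi^2\!:\,=\lim(\phi_\varepsilon^2+\log\varepsilon)$.

**Lemma 8.1.** *If the spectral gap is bounded below, then $\operatorname{av}\mathbb E_n\phi\to\hat U'(0)$ and $\operatorname{av}\mathbb E_n\!:\!\phi^2\!:\ \to\hat U''(0)$.*

*Proof.* Fix a small $\varepsilon$. We first show that $\phi_\varepsilon(x_n)^2$ is uniformly integrable.

By Prékopa's theorem, the law of $c$ is log-concave, and so is the density of $X$ with respect to the GFF. As in (2.5), $X_\varepsilon(x)-\mathbb E_nX_\varepsilon(x)$ is sub-Gaussian. Its variance parameter is bounded, by the assumptions on the gap and the systole.

We have $\mathbb E_nX=-\gamma\mu\,G\big(\langle V_\gamma\rangle-\hat U(\gamma)\big)$. By (8.1) and the spectral gap, $\operatorname{av}|\mathbb E_nX|^2\to0$. So $X_\varepsilon(x_n)^2$ is uniformly integrable.

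By part 1 of Theorem 1.4, $\phi_\varepsilon(x_n)$ is tight, and hence so is $c$. A tight family of log-concave laws has bounded moments. This proves the claim. Therefore the first two moments of $\phi_\varepsilon(x_n)$ converge to their ZZ values. By (4.4), the first of these values is $\hat U'(0)$.

It remains to remove $\varepsilon$ from the second moment. Consider $\mathbb P_{B,u}$, where $B$ is a fixed disc centred at $0$ and $u$ is any admissible function. Let $\varepsilon'<\varepsilon$ and $h(y)=\min\big(\log_+\frac\varepsilon{|y|},\log\frac\varepsilon{\varepsilon'}\big)$. For Euclidean circle averages about $0$, integration by parts gives
$$\mathbb E_{B,u}[\phi_{\varepsilon'}-\phi_\varepsilon]=-\gamma\mu\,\mathbb E_{B,u}M(h),$$
$$\mathbb E_{B,u}[\phi_{\varepsilon'}^2-\phi_\varepsilon^2]-\log\tfrac\varepsilon{\varepsilon'}=-\gamma\mu\,\mathbb E_{B,u}\big[M(h)(\phi_{\varepsilon'}+\phi_\varepsilon)\big].$$
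Near $0$, the density $\langle V_\gamma\rangle_{B,u}$ is bounded uniformly in $u$. By (2.6), inserting $V_\gamma(y)$ changes the mean of either circle average by at most $\gamma G_B(0,y)$. So the last expression is at most $C\varepsilon(1+|\mathbb E_{B,u}\phi_\varepsilon|)$ in absolute value.

By the Markov property, the limit $\varepsilon\to0$ is therefore uniform in $n$. It is also uniform in $\lambda\ge0$ for the measures $\mathbb P_\lambda$. For these measures, $\mathbb E_\lambda\!:\!\phi^2\!:\!(0)$ is the second derivative of $\langle V_\alpha(0)\rangle_\lambda$ at $\alpha=0$, which tends to $\hat U''(0)$ by (4.4). ∎

### 8.3 Proof of Theorem 1.4(2)

Both sides are proportional to $\mu^{-Q/\gamma}$, so we may take $\mu=Q/(2\pi\gamma)$. We now let $\gamma$ vary and write $\hat U_\gamma=e^{L_\gamma}$. Define
$$S_\gamma=\frac Q{2\pi\gamma}\Big(M_\gamma(\Sigma_n)-A-\gamma\int\phi\,dv\Big),\qquad S_0=\frac1{2\pi}\int:\!\phi^2\!:dv,$$
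$$f_n(\gamma)=\frac1{2\mathbf g_n-2}\log\int\mathbb E\,e^{-S_\gamma}\,dc .$$
For $\gamma=0$ the field is Gaussian, with covariance $2\pi(\Delta+2)^{-1}$. On the hyperbolic plane this kernel is $-\log d+R_0+o(1)$ at small distance $d$, where $R_0=\log2-1$. So (8.2) and Lemma 8.1 hold for $\gamma=0$ with $\hat U_0(\alpha)=e^{R_0\alpha^2/2}$.

**1. Interpolation in $\gamma$.** Put
$$J(\gamma,\gamma')=\frac{Q(\gamma')}{\gamma'}\big(\hat U_\gamma(\gamma')-1-\gamma'\hat U_\gamma'(0)\big),\qquad J(\gamma,0)=\hat U_\gamma''(0).$$
Apply Jensen's inequality under the measure with parameter $\gamma$. Together with (8.2) and Lemma 8.1, it gives
$$\liminf_n\big(f_n(\gamma')-f_n(\gamma)\big)\ge J(\gamma,\gamma)-J(\gamma,\gamma')\qquad\text{for }\gamma,\gamma'\in[0,2).\tag{8.3}$$
The function $J$ is smooth on $(0,2)^2$. We use (8.3) in both directions along a fine partition of $[\gamma_0,\gamma_1]$, and obtain
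$$\lim_n\big(f_n(\gamma_1)-f_n(\gamma_0)\big)=\int_{\gamma_0}^{\gamma_1}\Big(\frac{dQ}{d\gamma}L_\gamma'(0)-\frac Q\gamma L_\gamma'(\gamma)\Big)d\gamma .\tag{8.4}$$

As $\gamma\to0$, formula (A.1) shows that $L_\gamma''\to R_0$ locally uniformly. Also $L_\gamma(0)=L_\gamma(\gamma)=0$. Hence $J(\gamma,\gamma)$, $J(\gamma,0)$ and $J(0,\gamma)$ all tend to $R_0=J(0,0)$. By (8.3), $\limsup_n|f_n(\gamma)-f_n(0)|\to0$ as $\gamma\to0$.

The integral (8.4) is evaluated in the Appendix. With $\gamma_E$ denoting Euler's constant, the result is
$$\lim_n\big(f_n(\gamma)-f_n(0)\big)=\log\mathcal N+Q^2(\tfrac12-\log2)+\frac Q\gamma-\big(1+\gamma_E+\tfrac12\log2\pi-\log2\big).\tag{8.5}$$

**2. The Gaussian term.** The finite part of the spectral zeta function of $\Delta+m^2$ at $1$ is
$$\frac1{2\pi}\int\big(R_m(x)+\gamma_E-\log2\big)\,dv,$$
where $R_m(x)$ is the constant term on the diagonal of the kernel of $2\pi(\Delta+m^2)^{-1}$. This finite part is the derivative of $\log\det(\Delta+m^2)$ with respect to $m^2$. Integrating from $m^2=0$ to $m^2=2$ gives
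$$\Big(\frac{\det'\Delta}A\Big)^{-1/2}\int\mathbb E\,e^{-S_0}dc=C\,\det(\Delta+2)^{-1/2}\,e^{(2\mathbf g-2)(\gamma_E-\log2)},\tag{8.6}$$
with an absolute constant $C$.

Sarnak's formula [Sa] states that
$$\log\det(\Delta+2)=\log Z_{\rm Sel}(2)+(2\mathbf g-2)\big(2\zeta'(-1)-\tfrac94+\tfrac32\log2\pi\big),\tag{8.7}$$
where $Z_{\rm Sel}$ is the Selberg zeta function.

Here $\log Z_{\rm Sel}(2)=o(\mathbf g_n)$. Indeed, by the trace formula and the systole bound, its absolute value is at most $C\int_{\Sigma_n}\sum_{T\ne1}e^{-2d(x,Tx)}dv(x)$, where $T$ runs over the deck group. The integrand is bounded and tends to zero with increasing injectivity radius.

Finally, $(2\mathbf g_n-2)^{-1}\log Z(\Sigma_n)$ is the sum of three terms: $f_n(\gamma)-f_n(0)$, the term $-Q/\gamma$, and $(2\mathbf g_n-2)^{-1}$ times the logarithm of (8.6). By (8.5)–(8.7), it converges to
$$\log\mathcal N+Q^2(\tfrac12-\log2)+\tfrac18-\tfrac54\log2\pi-\zeta'(-1).\qquad∎$$

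## Appendix A. Special functions

Let $\psi=\Gamma'/\Gamma$ and $\Lambda=\log(\pi\mu\,l(b^2))$. From (1.1),
$$L_\gamma'(\alpha)=-\frac\Lambda{2b}-\frac1{Q-\alpha}+b\,\psi\big(1+b(Q-\alpha)\big)+\frac1b\,\psi\Big(1+\frac{Q-\alpha}b\Big)-(Q-\alpha)\log2 .\tag{A.1}$$

Put $\dot Q=1-b^{-2}$. In the variable $b$, the integrand of (8.4) is $\dot QL_\gamma'(0)-(1+b^{-2})L_\gamma'(2b)$. Using $\psi(x+1)=\psi(x)+1/x$, it equals
$$\frac\Lambda{b^3}+\Big(b-\frac1b\Big)\psi(2+b^2)-Q\,\psi(2-b^2)-\frac2{b^3}\psi(2+b^{-2})-\frac{\dot Q}Q+\frac{1+b^2}{b(1-b^2)}+b+\frac2b-2Q\dot Q\log2 .$$
The same recursion shows that this is the derivative in $b$, at fixed $\mu$, of $\log\mathcal N+Q^2(\frac12-\log2)$.

The derivative of $\log\mathcal N+2\pi\mu$ in $\mu$ vanishes at $\mu=Q/(2\pi\gamma)$. So along this curve, a primitive of the integrand is
$$\log\mathcal N+Q^2(\tfrac12-\log2)+Q/\gamma .$$

To find its limit as $b\to0$, put $y=1+b^{-2}$. Then $\pi\mu=y/4$, $Q/\gamma=y/2$ and $Q^2=y+1+o(1)$. Also $l(b^2)=(y-1)e^{-2\gamma_Eb^2+O(b^6)}$. Stirling's formula gives
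$$\log\mathcal N=y\log2-y+\tfrac12+\gamma_E+\tfrac12\log2\pi+o(1).$$
So the primitive tends to $1+\gamma_E+\frac12\log2\pi-\log2$. This proves (8.5).

## References

[AH] S. Albeverio, R. Høegh-Krohn, The Wightman axioms and the mass gap for strong interactions of exponential type in two-dimensional space-time, *J. Funct. Anal.* 16 (1974).

[ARS] M. Ang, G. Remy, X. Sun, FZZ formula of boundary Liouville CFT via conformal welding, arXiv:2104.09478.

[ARSZ] M. Ang, G. Remy, X. Sun, T. Zhu, Derivation of all structure constants for boundary Liouville CFT, arXiv:2305.18266.

[BGKRV] G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, The Virasoro structure and the scattering matrix for Liouville conformal field theory, arXiv:2204.02745.

[BGKRX] G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, Virasoro conformal blocks and modular functor from Liouville CFT, arXiv:2610.03540.

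[BL] H. Brascamp, E. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).

[BSS] N. Berestycki, S. Sheffield, X. Sun, Equivalence of Liouville measure and Gaussian free field, *Ann. Inst. H. Poincaré Probab. Statist.* 59 (2023).

[Ca] J. Cardy, Boundary conditions, fusion rules and the Verlinde formula, *Nucl. Phys. B* 324 (1989).

[CER] S. Collier, L. Eberhardt, V. Rodriguez, Liouville theory on arbitrary surfaces and Virasoro crossing kernels, arXiv:2612.03690.

[DJ] E. D'Hoker, R. Jackiw, Space-translation breaking and compactification in the Liouville theory, *Phys. Rev. Lett.* 50 (1983).

[DKRV] F. David, A. Kupiainen, R. Rhodes, V. Vargas, Liouville quantum gravity on the Riemann sphere, *Comm. Math. Phys.* 342 (2016).

[FZZ] V. Fateev, A. Zamolodchikov, Al. Zamolodchikov, Boundary Liouville field theory I, arXiv:hep-th/0001012.

[GKRV1] C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, Conformal bootstrap in Liouville theory, *Acta Math.* 233 (2024).

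[GKRV2] C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, Segal's axioms and bootstrap for Liouville theory, arXiv:2112.14859.

[GRS] F. Guerra, L. Rosen, B. Simon, The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics, *Ann. of Math.* 101 (1975).

[GRV] C. Guillarmou, R. Rhodes, V. Vargas, Polyakov's formulation of 2d bosonic string theory, *Publ. Math. IHÉS* 130 (2019).

[GRVW] C. Guillarmou, R. Rhodes, V. Vargas, B. Wu, Conformal bootstrap for surfaces with boundary in Liouville CFT. Part 1: Segal axioms, arXiv:2408.13133.

[GRW] C. Guillarmou, R. Rhodes, B. Wu, Conformal bootstrap for surfaces with boundary in Liouville CFT. Part II: spectral resolution and bootstrap, arXiv:2610.03539.

[Ho] R. Holley, Remarks on the FKG inequalities, *Comm. Math. Phys.* 36 (1974).

[Is] N. Ishibashi, The boundary and crosscap states in conformal field theories, *Mod. Phys. Lett. A* 4 (1989).

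[Ke] J. Keller, On solutions of $\Delta u=f(u)$, *Comm. Pure Appl. Math.* 10 (1957).

[KRV1] A. Kupiainen, R. Rhodes, V. Vargas, Local conformal structure of Liouville quantum gravity, *Comm. Math. Phys.* 371 (2019).

[KRV2] A. Kupiainen, R. Rhodes, V. Vargas, Integrability of Liouville theory: proof of the DOZZ formula, *Ann. of Math.* 191 (2020).

[Ma] E. Martinec, The annular report on non-critical string theory, arXiv:hep-th/0305148.

[Mi] M. Mirzakhani, Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus, *J. Differential Geom.* 94 (2013).

[MT] P. Menotti, E. Tonni, The tetrahedron graph in Liouville theory on the pseudosphere, *Phys. Lett. B* 586 (2004).

[Os] R. Osserman, On the inequality $\Delta u\ge f(u)$, *Pacific J. Math.* 7 (1957).

[Pr] A. Prékopa, On logarithmic concave measures and functions, *Acta Sci. Math. (Szeged)* 34 (1973).

[RV] R. Rhodes, V. Vargas, Gaussian multiplicative chaos and applications: a review, *Probab. Surv.* 11 (2014).

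[Sa] P. Sarnak, Determinants of Laplacians, *Comm. Math. Phys.* 110 (1987).

[Sh] A. Shamov, On Gaussian multiplicative chaos, *J. Funct. Anal.* 270 (2016).

[Te] J. Teschner, On the Liouville three-point function, *Phys. Lett. B* 363 (1995).

[Wu] B. Wu, Conformal bootstrap on the annulus in Liouville CFT, arXiv:2203.11830.

[ZZ] A. Zamolodchikov, Al. Zamolodchikov, Liouville field theory on a pseudosphere, arXiv:hep-th/0101152.
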